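\documentclass[12pt]{amsart}
\usepackage{amssymb}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\swapnumbers
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Real regulators of K3 surfaces and cubic fourfolds]
{Density of real regulators\\ of K3 surfaces and cubic fourfolds}
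\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real regulator on $K_1$ of a smooth projective variety
over an algebraically closed subfield of $\C$.
We show that its image is dense for every K3 surface,
every abelian surface and every smooth cubic fourfold.
In particular, these varieties satisfy
Beilinson's Hodge-$\sD$-conjecture for $K_1$,
which Chen and Lewis proved for general K3 and abelian surfaces.
The same holds for elliptic surfaces over $\P^1$
of Mordell-Weil rank at least two.
The cycles come from torsion values of a section of an abelian scheme,
and the main external input is Gao's theorem on the rank of the Betti map.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and overview}
Let $k$ be an algebraically closed subfield of $\C$,
and let $X$ be a smooth projective variety of dimension $n$ over $k$.
Cohomology and differential forms will refer to $X(\C)$,
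and we put $H^{p,p}(X,\R):=H^{p,p}(X)\cap H^{2p}(X,\R)$.
An element of the higher Chow group $\CH^{p+1}(X,1)$ is represented by
a finite sum $\xi=\sum_j (Z_j,f_j)$,
where $Z_j\subset X$ is a subvariety of codimension $p$,
$f_j\in k(Z_j)^\times$, and $\sum_j\div(f_j)=0$.
The real regulator is the homomorphism
\begin{equation}\label{eq:reg}
r:\CH^{p+1}(X,1)\to H^{p,p}(X,\R),
\qquad
\langle r(\xi),\omega\rangle=\sum_j\int_{Z_j}\log|f_j|\,\omega .
\end{equation}
Here $\omega$ runs over the closed real $(n-p,n-p)$-forms
and $\langle\ ,\ \rangle$ is the Poincar\'e pairing.

Beilinson's Hodge-$\sD$-conjecture for $K_1$ (see \cite{Bei}, \cite{Jan})
says that the image of \eqref{eq:reg} spans $H^{p,p}(X,\R)$.
It fails for very general complex surfaces of large degree in $\P^3$,
by M\"uller-Stach \cite{MS},
but it is still expected when $k=\overline{\Q}$.
Constant functions $f_j$ account for the span of the algebraic classes,
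so the problem is to reach the transcendental part.
Beilinson \cite{Bei} constructed cycles for this purpose
on products of modular curves, using modular units.
Indecomposable cycles were found on quartic surfaces
by M\"uller-Stach \cite{MS},
and on quartic surfaces and cubic fourfolds by Collino \cite{Col}.
Chen and Lewis \cite{CL} then proved the conjecture
for general K3 and abelian surfaces (see also \cite{CDKL}).
Their proof is by degeneration,
and it leaves out an unspecified real analytic subset of the moduli space.

In this paper we remove the exceptional set,
and we treat cubic fourfolds by the same argument.
We also get more than the conjecture asks for:
the image of $r$ is itself dense.
Our cycles are supported on two smooth hyperplane sections $Y,Y'$,
and arise when a cycle on $Y\cap Y'$ is torsion on both $Y$ and $Y'$.
This way of producing elements of $\CH^{p+1}(X,1)$ is classical
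(cf.\ \cite{Bei}, \cite{MS}, \cite{Col}).
The use of Betti maps to find a dense set of torsion values is also well known.
See Andr\'e-Corvaja-Zannier \cite{ACZ},
and Voisin \cite{V2}, who applied it to Lagrangian fibrations and Chow rings.
The point here is that the regulators of all these cycles
are interpolated by one smooth function of the pair $(Y,Y')$ and the cycle.
If they are not dense, this function must be constant,
and then the potentials of a transcendental class on the various $Y$
glue together, which is impossible.

\subsection{Main results}\label{sec:main}
Two cases will be treated side by side.
\begin{itemize}
\item[(K3)] $X$ is a projective K3 surface over $k$, and $m=1$.
\item[(CF)] $X\subset\P^5$ is a smooth cubic fourfold over $k$, and $m=2$.
\end{itemize}
Thus $\dim X=2m$.
For $p\ne m$ the space $H^{p,p}(X,\R)$ is spanned by
a power of an ample class, so only $p=m$ is of interest.
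The known result is as follows.

\begin{theorem}[Chen-Lewis \cite{CL}]
Let $X$ be a polarized complex K3 surface or abelian surface
lying outside a certain proper real analytic subset of its moduli space.
Then $r(\CH^2(X,1))$ spans $H^{1,1}(X,\R)$.
\end{theorem}

We prove:

\begin{theorem}\label{thm:main}
For every $X$ as in {\rm (K3)} or {\rm (CF)}, the image of
\[ r:\CH^{m+1}(X,1)\to H^{m,m}(X,\R) \]
is dense.
In particular, the Hodge-$\sD$-conjecture for $K_1$ holds for $X$.
\end{theorem}

\begin{corollary}\label{cor:main}
The map $r:\CH^2(V,1)\to H^{1,1}(V,\R)$ has dense image
when $V$ is one of the following varieties over $k$:
\begin{enumerate}
\item a smooth projective surface of Kodaira dimension at most zero,
for instance an abelian surface;
\item the variety of lines on a smooth cubic fourfold.
\end{enumerate}
\end{corollary}

\begin{remark}
A dense subgroup of $\R^s$ with $s>0$ has rank at least $s+1$.
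Hence for every K3 surface of Picard number $\rho<20$,
the group $\CH^2(X,1)$ modulo the image of
$\operatorname{Pic}(X)\otimes k^\times$ has rank at least $21-\rho$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} includes the case $k=\overline{\Q}$.
It does not give Beilinson's finer conjecture,
which concerns integral classes over a fixed number field
and their relation to $L$-values
(see \cite{ABH} for recent work on curves of genus two).
\end{remark}

\subsection{Elliptic surfaces}
The method is not limited to surfaces of geometric genus one.
In \S\ref{sec:ell} we apply it to fibres and sections
of an elliptic fibration.

\begin{theorem}\label{thm:ell}
Let $X$ be a smooth projective surface over $k$
with a morphism $\pi:X\to\P^1$
whose generic fibre is an elliptic curve
having two $\Z$-linearly independent $k(t)$-rational points.
Then $r:\CH^2(X,1)\to H^{1,1}(X,\R)$ has dense image.
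\end{theorem}

The hypothesis is preserved by any base change $\P^1\to\P^1$.
So it covers surfaces of arbitrarily large geometric genus,
which need not be defined over $\overline{\Q}$.

\subsection{Organization of the paper}
Section \ref{sec:reg} contains preliminaries on regulators
and hyperplane sections.
In \S\ref{sec:tors} we prove a lemma on torsion values,
construct the cycles,
and deduce Theorem \ref{thm:main} and Corollary \ref{cor:main}
from Theorem \ref{thm:key}.
The latter is proved in \S\ref{sec:pf}.
Elliptic surfaces are the subject of \S\ref{sec:ell}.

\section{Regulators and hyperplane sections}\label{sec:reg}

\subsection{Potentials}
We normalize $dd^c=(i/\pi)\partial\bar\partial$,
so that the Poincar\'e-Lelong formula reads
$dd^c\log|f|=\delta_{\div(f)}$.

\begin{lemma}\label{lem:pl}
Let $Y$ be a smooth projective variety,
let $Z_j\subset Y$ be finitely many subvarieties of dimension $m$,
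and let $f_j\in k(Z_j)^\times$.
Put $z=\sum_j\div(f_j)$.
For every smooth $(m-1,m-1)$-form $u$ on $Y$ we have
\[ \sum_j\int_{Z_j}\log|f_j|\,dd^cu=\int_z u . \]
\end{lemma}
\begin{proof}
Apply the Poincar\'e-Lelong formula on a resolution of each $Z_j$.
\end{proof}

\subsection{Algebraic classes}
For a smooth projective variety $V$ over $k$,
let $\Alg^p(V)\subset H^{p,p}(V,\R)$ be the real span
of the classes of subvarieties of codimension $p$.
It does not change when $k$ is replaced by $\C$.
For such a subvariety $Z$ and $c\in k^\times$ we have
\begin{equation}\label{eq:dec}
r(Z,c)=\log|c|\cdot[Z].
\end{equation}
As $\log|k^\times|$ is dense in $\R$,
the closure of the image of $r$ contains $\Alg^p(V)$.

If $V^\circ\subset V_\C$ is a dense Zariski open set,
the kernel of $H^2(V,\R)\to H^2(V^\circ,\R)$ is spanned by
the classes of the divisors contained in $V_\C\setminus V^\circ$.
In particular
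\begin{equation}\label{eq:gysin}
\ker\big(H^2(V,\R)\to H^2(V^\circ,\R)\big)\subset\Alg^1(V).
\end{equation}

\begin{lemma}\label{lem:dual}
Let $X$ be a smooth projective surface or a smooth cubic fourfold,
and write $\dim X=2m$.
Suppose that $r(\CH^{m+1}(X,1))$ is not dense.
Then there is a closed real $(m,m)$-form $\omega$ such that
\begin{enumerate}
\item $\langle r(\xi),\omega\rangle\in\Z$ for all $\xi\in\CH^{m+1}(X,1)$;
\item $[\omega]$ is orthogonal to $\Alg^m(X)$;
\item $[\omega]\notin\Alg^m(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A proper closed subgroup of a finite dimensional real vector space
is killed by a non-trivial unitary character.
The Poincar\'e pairing is perfect on $H^{m,m}(X,\R)$,
so there is a class $[\omega]\ne0$ satisfying (1).
Taking $c=2^{1/N}$ in \eqref{eq:dec} and letting $N\to\infty$ gives (2).
In particular $[\omega]$ is orthogonal to $h^m$, where $h$ is an ample class.
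Since $H^{2m+2}(X,\R)$ is one-dimensional, $[\omega]$ is primitive.
By the Hodge-Riemann relations $\langle\omega,\omega\rangle\ne0$,
and (3) follows from (2).
\end{proof}

\subsection{Hyperplane sections}\label{sec:hyp}
Let $X$ be as in \S\ref{sec:main}.
We fix a line bundle $L$ on $X$ and a variety $F$ as follows.
\begin{itemize}
\item[(K3)]
$L$ is very ample and $H^1(X,T_X\otimes L^{-1})=0$.
Any large power of an ample bundle will do.
We put $F=X$, viewed as the variety of points of $X$.
\item[(CF)]
$L=\sO_X(1)$, and $F$ is the variety of lines on $X$.
\end{itemize}
Each $\ell\in F$ is thus a subvariety of $X$ of dimension $m-1$.
Integration along these subvarieties sends an $(m,m)$-form $\omega$ on $X$
to a $(1,1)$-form $\omega_F$ on $F$.
It induces a map
\[ \alpha:H^{2m}(X,\R)\to H^2(F,\R), \]
which is the identity in (K3).

Put $g:=\dim|L|$, and let $U\subset|L|$ be the open set of smooth members.
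For $Y\in U$, let $F_Y:=\{\ell\in F\mid\ell\subset Y\}$,
and let $J_Y$ be the Albanese variety of $F_Y$.
For $\ell,\ell'\in F_Y$ we write $[\ell-\ell']_Y\in J_Y$
for the image of the zero-cycle $\ell-\ell'$ on $F_Y$.

\begin{proposition}\label{prop:facts}
${}$
\begin{enumerate}
\item
$F$ is smooth, projective and connected of dimension $2m$.
The $F_Y$ form a smooth projective family over $U$
of connected varieties of dimension $m$.
The $J_Y$ form a principally polarized abelian scheme
of relative dimension $g$,
and $H_1(J_Y,\Q)\cong H_{2m-1}(Y,\Q)$ as local systems on $U$.
\item
If $Y,\ell,\ell'$ are defined over $k$ and $N[\ell-\ell']_Y=0$,
then the cycle $N(\ell-\ell')$ on $Y$
is rationally equivalent to zero over $k$.
\item
$\alpha$ is an isomorphism, and $\alpha^{-1}(\Alg^1(F))=\Alg^m(X)$.
\item
The monodromy group of $H_1(J_Y,\Q)$ over $U$
is Zariski dense in the symplectic group $\Sp_{2g}$.
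\item
The map $Y\mapsto J_Y$ from $U$ to the moduli space
of principally polarized abelian varieties has $g$-dimensional image.
\end{enumerate}
\end{proposition}
\begin{proof}
In (K3), $F_Y=Y$ is a curve of genus $g$ and $J_Y$ is its Jacobian,
so (1)--(3) are clear.
In (CF) we have $g=5$.
Then (1) is due to Clemens-Griffiths \cite{CG},
who identified $J_Y$ with the intermediate Jacobian of $Y$
(see also \cite[Chapters 2, 5]{Huy}).
The Abel-Jacobi map is injective on algebraically trivial $1$-cycles
of a smooth complex cubic threefold modulo rational equivalence
(\cite[Theorem 1]{BS}, \cite[Chapter 5]{Huy}).
This gives (2), since $\CH_1(Y)\to\CH_1(Y_\C)$ is injective.
For (3), $\alpha$ comes from an isomorphism of rational Hodge structures
by Beauville-Donagi \cite{BD},
and rational Hodge classes on $X$ are algebraic by Zucker \cite{Zuc}.

In both cases $H^{2m-1}(X,\Q)=0$,
so all of $H^{2m-1}(Y,\Q)$ is vanishing cohomology.
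Hence (4) is the Kazhdan-Margulis theorem
on Lefschetz pencils with odd-dimensional fibres
\cite[Th\'eor\`eme 5.10]{Del}.

It remains to prove (5).
In (K3), the vanishing of $H^0(X,T_X)$ and $H^1(X,T_X\otimes L^{-1})$
gives $H^0(Y,T_X|_Y)=0$.
So the Kodaira-Spencer map $H^0(Y,N_{Y/X})\to H^1(Y,T_Y)$ is injective,
and we conclude by Torelli's theorem.
In (CF), Sacc\`a \cite{Sac} proved, for every smooth cubic fourfold,
that the family of intermediate Jacobians over $U$
extends to a Lagrangian fibration of a projective hyper-K\"ahler manifold
over $|L|$.
Bakker \cite{Bak} proved that the period map of such a fibration
is either constant or generically finite.
It is not constant, because the monodromy is infinite by (4).
\end{proof}

\section{Torsion values}\label{sec:tors}

\subsection{The Betti map}\label{sec:betti}
Let $B$ be a smooth irreducible variety of dimension $d$ over $k$.
Let $\sA\to B$ be an abelian scheme of the same relative dimension $d$,
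and let $\nu$ be a section.
Write $\Lambda$ for the local system $H_1(\sA_b,\Z)$ on $B(\C)$,
so that $\sA_b(\C)=\Lambda_{b,\R}/\Lambda_b$.
Over a simply connected open set, $\nu$ lifts to a real analytic map
$\beta$ with values in $\Lambda_\R\cong\R^{2d}$, called the \emph{Betti map}.
It is unique up to adding an element of $\Lambda$,
so $d\beta$ is a global closed $1$-form with values in $\Lambda_\R$.
We have $N\nu(b)=0$ if and only if $N\beta(b)\in\Lambda$.

We call $b\in B(\C)$ \emph{regular}
if $d\beta$ is an isomorphism of real vector spaces at $b$.
If there is one regular point,
then the regular points form a dense open set, by analyticity.
A regular point $b$ with $N\nu(b)=0$ is an isolated zero of $N\nu$,
and therefore lies in $B(k)$.

\begin{theorem}[Gao {\cite[Theorem 1.1]{Gao}}]\label{thm:gao}
Suppose that the following conditions hold.
\begin{enumerate}
\item
Every abelian subvariety of the geometric generic fibre of $\sA$
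comes from an abelian subscheme of $\sA$.
\item
No positive multiple of $\nu$ lies in a proper abelian subscheme.
\item
For every abelian subscheme $\sB\subset\sA$,
the image of $B$ under the moduli map of $\sA/\sB$
has dimension at least the relative dimension of $\sA/\sB$.
\end{enumerate}
Then there is a regular point.
\end{theorem}

Indeed, (1) and (2) imply that the multiples of $\nu(B)$
are Zariski dense in $\sA$.
Under this hypothesis, Gao shows that
the generic rank of $\beta$ is less than $2d$ only if, for some $\sB$,
the image of $\nu(B)$ in the universal abelian variety
attached to $\sA/\sB$ has dimension less than
the relative dimension of $\sA/\sB$.
This image dominates the image of $B$ in the moduli space,
so (3) rules it out.

\subsection{An integrality lemma}
We keep the notation of \S\ref{sec:betti}.

\begin{lemma}\label{lem:int}
Assume that there is a regular point
and that the dual local system $\Lambda^\vee$ has no non-zero global section.
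Let $R:B(\C)\to\R$ be a smooth function such that
\[ N\big(R(b)-R(b')\big)\in\Z \]
for all $N\ge1$ and all regular $b,b'$ with $N\nu(b)=N\nu(b')=0$.
Then $R$ is constant.
\end{lemma}
\begin{proof}
On the set $B^\circ$ of regular points
there is a unique continuous section $\lambda$ of $\Lambda_\R^\vee$
with $dR=\lambda(d\beta)$.
We first show that $\lambda$ is integral.
Near a regular point $\beta$ is a chart,
so $R=\rho\circ\beta$ for a smooth function $\rho$
on an open subset of $\Lambda_\R$.
Take $x$ in this subset, $e\in\Lambda$,
and points $x_N\in N^{-1}\Lambda$ converging to $x$.
Then
\[ \lambda(e)=\lim_{N\to\infty}N\big(\rho(x_N+e/N)-\rho(x_N)\big) \]
at the point $\beta^{-1}(x)$.
The terms on the right are integers by hypothesis.
So $\lambda$ takes values in $\Lambda^\vee$,
and it is locally constant on $B^\circ$.

Next we extend $\lambda$ across an arbitrary point $b_0\in B(\C)$.
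Work on a coordinate ball around $b_0$.
The map $\mu\mapsto\mu(d\beta)$ from $\Lambda_\R^\vee$
to the real analytic $1$-forms on the ball is injective,
because the ball contains regular points.
As its source is finite dimensional, there is an $s$ such that
\[ j_b:\mu\longmapsto\text{the $s$-jet of $\mu(d\beta)$ at $b$} \]
is injective for $b=b_0$.
For $b$ near $b_0$, the map $j_b$ then has a left inverse $\iota_b$
depending continuously on $b$.
If $b$ is regular, the $s$-jet of $dR$ at $b$ is $j_b(\lambda(b))$,
since $\lambda$ is constant near $b$.
Applying $\iota_b$ to the $s$-jet of $dR$
therefore extends $\lambda$ continuously to a neighbourhood of $b_0$.

Since $B^\circ$ is dense, these extensions agree
and take values in $\Lambda^\vee$.
They define a global section of $\Lambda^\vee$, which must be zero.
Hence $dR=0$.
\end{proof}

\subsection{The cycles and their regulators}\label{sec:key}
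We return to the setting of \S\ref{sec:hyp}.
Let $B$ be the variety of quadruples $b=(Y,Y',\ell,\ell')$ such that
\begin{itemize}
\item $Y,Y'\in U$ meet transversally;
\item $\ell,\ell'\in F$ are disjoint and contained in $Y\cap Y'$.
\end{itemize}
The intersection $Y\cap Y'$ consists of $2g-2\ge4$ points in (K3),
and it is a smooth cubic surface in (CF).
So $B\to U\times U$ is dominant with finite fibres.

Let $F^{(2)}\subset F\times F$ be the open set of disjoint pairs.
Such a pair imposes $2m$ independent conditions on $|L|$,
so the members of $|L|$ containing it form a projective bundle
$\Pi\to F^{(2)}$ of relative dimension $g-2m$.
We have an open immersion
\begin{equation}\label{eq:open}
B\subset\Pi\times_{F^{(2)}}\Pi .
\end{equation}
Hence $B$ is smooth and irreducible of dimension $2g$.
We define an abelian scheme $\sA\to B$ of relative dimension $2g$
and a section $\nu$ by
\[ \sA_b=J_Y\times J_{Y'},\qquad
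\nu(b)=\big([\ell-\ell']_Y,\ [\ell-\ell']_{Y'}\big). \]

Let $\omega$ be a closed real $(m,m)$-form on $X$
whose class is orthogonal to $\Alg^m(X)$.
For $Y\in U(\C)$ the space $H^{2m}(Y,\R)$ is one-dimensional,
and $\int_Y\omega\wedge c_1(L)^{m-1}=0$.
So $\omega|_Y$ is exact.
By the $\partial\bar\partial$-lemma,
$\omega|_Y=dd^cu_Y$ for a real $(m-1,m-1)$-form $u_Y$.
We define a smooth function on $F_Y$ by
\[ w_Y(\ell):=\int_\ell u_Y . \]
Integration along the fibres commutes with $dd^c$, so
\begin{equation}\label{eq:w}
dd^cw_Y=\omega_F|_{F_Y}.
\end{equation}
As $F_Y$ is compact and connected,
\eqref{eq:w} determines $w_Y$ up to a constant.
Moreover, $u_Y$ can be chosen to depend smoothly on $Y$.
Indeed, it can be written in terms of the Green operator
of the induced K\"ahler metric,
and this operator varies smoothly
because the Hodge numbers of $Y$ are constant \cite{KS}.
Therefore
\begin{equation}\label{eq:R}
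R_\omega(Y,Y',\ell,\ell'):=
\big(w_Y(\ell)-w_Y(\ell')\big)-\big(w_{Y'}(\ell)-w_{Y'}(\ell')\big)
\end{equation}
is a well-defined smooth function on $B(\C)$.

\begin{lemma}\label{lem:cycle}
Let $b\in B(k)$ satisfy $N\nu(b)=0$.
There is a class $\xi\in\CH^{m+1}(X,1)$ with
$\langle r(\xi),\omega\rangle=NR_\omega(b)$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:facts} (2) we can write
\[ N(\ell-\ell')=\sum_j\div(f_j)=\sum_j\div(f'_j), \]
with rational functions $f_j$ and $f_j'$
on $m$-dimensional subvarieties $Z_j\subset Y$ and $Z'_j\subset Y'$.
Put $\xi=\sum_j(Z_j,f_j)-\sum_j(Z'_j,f'_j)$.
Then apply Lemma \ref{lem:pl} to $u_Y$ and $u_{Y'}$.
\end{proof}

Two properties of this construction remain to be established.

\begin{theorem}\label{thm:key}
${}$
\begin{enumerate}
\item
The section $\nu$ has a regular point,
and $\Lambda^\vee$ has no non-zero global section.
\item
If $R_\omega$ is constant, then $[\omega]\in\Alg^m(X)$.
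\end{enumerate}
\end{theorem}

We postpone the proof to \S\ref{sec:pf} and first draw the consequences.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the image is not dense,
and take $\omega$ as in Lemma \ref{lem:dual}.
A regular point $b$ with $N\nu(b)=0$ lies in $B(k)$,
so $NR_\omega(b)\in\Z$ by Lemma \ref{lem:cycle}.
By Theorem \ref{thm:key} (1) and Lemma \ref{lem:int},
$R_\omega$ is constant.
Now Theorem \ref{thm:key} (2) contradicts Lemma \ref{lem:dual} (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $G\subset H^{1,1}(V,\R)$ be the closure of the image of $r$.
It is a subgroup containing $\Alg^1(V)$.
We use the compatibility of $r$ with algebraic correspondences
(see \cite{Bei}, \cite{Jan}).
In case (2), it shows that $G$ contains
$\alpha(H^{2,2}(X,\R))=H^{1,1}(V,\R)$.

Consider case (1).
If $H^{2,0}(V)=0$, then $\Alg^1(V)=H^{1,1}(V,\R)$.
Otherwise $V$ is birational to a K3 surface or an abelian surface.
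Let $X$ be that K3 surface, or the Kummer surface of that abelian surface.
The dominant rational map $V\dashrightarrow X$ induces
$\gamma:H^2(X,\Q)\to H^2(V,\Q)$, which is bijective on $H^{2,0}$.
A Hodge substructure complementary to the image of $\gamma$
is then of type $(1,1)$, so it consists of divisor classes.
Thus
\[ H^{1,1}(V,\R)=\gamma(H^{1,1}(X,\R))+\Alg^1(V)\subset G. \qedhere \]
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:pf}

Both assertions concern complex points, so we take $k=\C$ in this section.

\subsection{The rank of the Betti map}

\begin{lemma}\label{lem:mono}
The geometric generic fibre of $\sA$ has exactly four abelian subvarieties,
namely $0$, $J_Y\times0$, $0\times J_{Y'}$ and $J_Y\times J_{Y'}$.
The local system $\Lambda^\vee$ has no non-zero global section.
\end{lemma}
\begin{proof}
Since $B\to U\times U$ is a dominant morphism
of smooth irreducible varieties,
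the image of $\pi_1(B)$ has finite index in $\pi_1(U)\times\pi_1(U)$.
The group $\Sp_{2g}$ is connected.
So by Proposition \ref{prop:facts} (4),
every subgroup of finite index in $\pi_1(B)$
has Zariski dense image in $\Sp_{2g}\times\Sp_{2g}$.
Under such a subgroup,
\[ \Lambda_\Q=H_1(J_Y,\Q)\oplus H_1(J_{Y'},\Q) \]
is a sum of two non-trivial, non-isomorphic irreducible representations.
This proves the second assertion.
The first follows too, because the homology of an abelian subvariety
of the geometric generic fibre is stable under a subgroup of finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key} {\rm (1)}]
We check the conditions of Theorem \ref{thm:gao}.
Condition (1) is given by Lemma \ref{lem:mono}.

For (2), it suffices by symmetry to show that
the first component of $\nu$ is not torsion.
The variety of triples $(Y,\ell,\ell')$ with $Y\in U$ and $\ell,\ell'\in F_Y$
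is irreducible, by Proposition \ref{prop:facts} (1).
By \eqref{eq:open}, the image of $B$ in it is open.
If $N[\ell-\ell']_Y$ vanished on $B$,
it would therefore vanish for all $Y\in U$ and all $\ell,\ell'\in F_Y$.
This is impossible, since these points generate $J_Y\ne0$.

For (3), recall that $B\to U\times U$ is dominant.
By Proposition \ref{prop:facts} (5),
the moduli map of either quotient $J_Y$, $J_{Y'}$
has $g$-dimensional image.
A principally polarized abelian variety has only finitely many
decompositions as a product of two principally polarized ones.
So the moduli map of $J_Y\times J_{Y'}$ has $2g$-dimensional image.
There is nothing to check for the zero quotient.
\end{proof}

\subsection{Gluing the potentials}
The next lemma says that a $(1,1)$-form on $F$
is determined at a point by its restrictions
to the varieties $F_Y$ in a single pencil.

\begin{lemma}\label{lem:herm}
Let $(Y,Y',\ell,\ell')\in B$.
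Let $\{Y_t\}_{t\in T}$ be the smooth members
of the pencil spanned by $Y$ and $Y'$.
A Hermitian form $H$ on $T_\ell F$
that vanishes on $T_\ell F_{Y_t}$ for all $t\in T$ is zero.
\end{lemma}
\begin{proof}
The set $T$ is Zariski open in $\P^1$, hence connected.
The spaces $E_t=T_\ell F_{Y_t}$ form a holomorphic subbundle
of the trivial bundle $T\times T_\ell F$.
The restriction of $H$ to $E_t\times E_s$
is holomorphic in $t$ and antiholomorphic in $s$,
and it vanishes for $t=s$.
By the identity theorem it vanishes for all $t,s\in T$.
So $H$ is zero on the span of the $E_t$,
and it suffices to show that
\[ T_\ell F_Y+T_\ell F_{Y'}=T_\ell F . \]
In (K3) this is the transversality of $Y$ and $Y'$.
In (CF) we have
\[ T_\ell F_Y\cap T_\ell F_{Y'}=H^0(\ell,N_{\ell/Y\cap Y'})
=H^0(\P^1,\sO(-1))=0 . \]
The two subspaces have dimension $2$, and $\dim T_\ell F=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key} {\rm (2)}]
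Exchanging $Y$ and $Y'$ changes the sign of \eqref{eq:R}.
So the constant function $R_\omega$ is zero.

Let $\Omega\subset F^{(2)}$ be the image of $B$.
It is Zariski open by \eqref{eq:open}.
For $(\ell,\ell')\in\Omega$, consider the continuous function
\[ Y\longmapsto w_Y(\ell)-w_Y(\ell') \]
on the set of $Y\in U$ containing $\ell$ and $\ell'$.
It takes equal values at $Y$ and $Y'$
whenever $(Y,Y',\ell,\ell')\in B$.
Such pairs $(Y,Y')$ are dense by \eqref{eq:open},
so the function is constant.
Call its value $v(\ell,\ell')$.
The function $v$ is smooth on $\Omega$,
because $Y$ can locally be chosen
to depend holomorphically on $(\ell,\ell')$.

Fix $\ell'$ such that
$F^\circ:=\{\ell\in F\mid(\ell,\ell')\in\Omega\}$ is not empty.
On this dense Zariski open subset of $F$, put
\[ \eta:=\omega_F-dd^c\,v(\,\cdot\,,\ell'). \]
If $Y\in U$ contains $\ell'$,
then $v(\,\cdot\,,\ell')=w_Y-w_Y(\ell')$ on $F_Y\cap F^\circ$.
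By \eqref{eq:w}, the restriction of $\eta$ to $F_Y\cap F^\circ$ is zero.
Now let $\ell\in F^\circ$, and choose $(Y,Y',\ell,\ell')\in B$.
Every member of the pencil spanned by $Y$ and $Y'$
contains both $\ell$ and $\ell'$.
So Lemma \ref{lem:herm} shows that $\eta$ vanishes at $\ell$.

We have shown that $\omega_F$ is exact on $F^\circ$.
By \eqref{eq:gysin} we get $\alpha([\omega])\in\Alg^1(F)$,
and Proposition \ref{prop:facts} (3) gives $[\omega]\in\Alg^m(X)$.
\end{proof}

\section{Elliptic surfaces}\label{sec:ell}

\subsection{Betti maps of sections}
Let $\pi:X\to\P^1$ be as in Theorem \ref{thm:ell},
with zero section $O$ and independent sections $P,Q$.
We may assume $H^{2,0}(X)\ne0$,
since otherwise $H^{1,1}(X,\R)=\Alg^1(X)$.
Let $B\subset\P^1$ be a non-empty affine open set over which $\pi$ is smooth.
We apply \S\ref{sec:betti} to the elliptic scheme
$X^\circ:=\pi^{-1}(B)$, whose fibres we denote by $E_t$.
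The Betti map of a section $S$ is written $\beta^S=(\beta^S_1,\beta^S_2)$.

Over a disc with coordinate $t$ we have $E_t=\C/(\Z+\Z\tau(t))$,
with $\tau$ holomorphic.
Write the coordinate on $\C$ as $z=x_1+\tau x_2$ with $x_1,x_2\in\R$.
Then
\[ \theta:=dx_1+\tau\,dx_2=dz-x_2\,d\tau \]
is a form of type $(1,0)$ on the part of $X^\circ$ over the disc.
Hence
\begin{equation}\label{eq:psi}
d\beta_1^S+\tau\,d\beta_2^S=S^*\theta=\psi_S\,dt
\end{equation}
for a real analytic function $\psi_S$.
It follows that $d\beta^S$ has rank $2$ where $\psi_S\ne0$
and vanishes elsewhere.

\begin{lemma}\label{lem:ell}
${}$
\begin{enumerate}
\item $\Lambda^\vee$ has no non-zero global section.
\item The forms $d\beta^P$ and $d\beta^Q$ are linearly independent over $\R$.
In particular, each of $P$ and $Q$ has a regular point.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the theorem of the fixed part,
the invariants of $\Lambda_\Q^\vee$ form a constant Hodge substructure
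of weight one.
If it is non-zero, it has rank $2$.
Then $X^\circ_\C$ is a constant family, which contradicts $H^{2,0}(X)\ne0$.

(2) The class $[d\beta^S]\in H^1(B,\Lambda_\R)$
is the cohomology class of the normal function $S$.
It is rational and additive in $S$.
Since $H^2(B,\R)=0$, the Leray spectral sequence embeds
$H^1(B,\Lambda_\R)$ into $H^2(X^\circ,\R)$.
Up to sign, this sends $[d\beta^S]$ to the class of the divisor $S-O$
(see \cite[\S 8.2]{V1}).

Suppose that $d\beta^P$ and $d\beta^Q$ are dependent over $\R$.
Then their classes are dependent over $\Q$.
So $[d\beta^S]=0$ for some section $S=aP+bQ$
with $(a,b)\in\Z^2\setminus\{0\}$.
The class of $S-O$ in $H^2(X,\Q)$ is then
a combination of components of fibres.
By the Shioda-Tate theorem \cite[Theorem 1.3]{Shi},
applied to the relatively minimal model, $S$ is torsion.
This contradicts the independence of $P$ and $Q$.
\end{proof}

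\subsection{Proof of Theorem \ref{thm:ell}}
Suppose that the image of $r$ is not dense,
and take $\omega$ as in Lemma \ref{lem:dual}.
It has integral zero on every curve.
So there is a smooth function $w$ on $X^\circ$ such that
\[ \eta:=\omega-dd^cw \]
restricts to zero on each fibre.
For the same reason, each section $S$ has a smooth function $w_S$ on $\P^1$
with $dd^cw_S=S^*\omega$.
For $S\in\{P,Q\}$ and $t\in B(\C)$, put
\[ R_S(t):=w(S(t))-w(O(t))-w_S(t)+w_O(t). \]

\begin{lemma}\label{lem:ell2}
We have $S^*\eta=O^*\eta$ on $B$ for $S=P,Q$.
\end{lemma}
\begin{proof}
Let $t,t'$ be regular points for $S$ at which $NS$ vanishes.
They lie in $B(k)$.
Choose functions $f$ on $E_t$, $f'$ on $E_{t'}$ and $h$ on $\P^1$ with
\begin{gather*}
\div(f)=N[S(t)]-N[O(t)],\qquad \div(f')=N[S(t')]-N[O(t')],\\
\div(h)=[t]-[t'].
\end{gather*}
Then
\[ \xi=(E_t,f)-(E_{t'},f')-(S,h^N)+(O,h^N) \]
defines a class in $\CH^2(X,1)$.
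By Lemma \ref{lem:pl},
\[ N\big(R_S(t)-R_S(t')\big)=\langle r(\xi),\omega\rangle\in\Z . \]
Lemmas \ref{lem:int} and \ref{lem:ell} show that $R_S$ is constant.
Hence $O^*\eta-S^*\eta=dd^cR_S=0$.
\end{proof}

We now determine $\eta$ over a disc.
It is real, of type $(1,1)$ and zero on fibres.
So there are smooth functions $\varphi$ and $c$, with $c$ real, such that
\begin{align*}
\eta&=\varphi\,\bar\theta\wedge dt+\bar\varphi\,\theta\wedge d\bar t
+ic\,dt\wedge d\bar t\\
&=dx_1\wedge2\Re(\varphi\,dt)+dx_2\wedge2\Re(\bar\tau\varphi\,dt)
+ic\,dt\wedge d\bar t .
\end{align*}
Expand the equation $d\eta=0$ in the coordinates $(t,x_1,x_2)$.
The terms containing $dx_1\wedge dx_2$ give
$\bar\tau\,\partial\varphi/\partial x_1=\partial\varphi/\partial x_2$.
Thus $\varphi$ is antiholomorphic on each compact fibre,
and it depends on $t$ only.
The remaining terms then show that
each $\partial c/\partial x_j$ depends on $t$ only.
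As $c$ is periodic in $x_1$ and $x_2$, it too depends on $t$ only.
By \eqref{eq:psi} we obtain
\[ S^*\eta-O^*\eta=(\bar\varphi\,\psi_S-\varphi\,\bar\psi_S)\,dt\wedge d\bar t. \]
So Lemma \ref{lem:ell2} says that
$\bar\varphi\psi_P$ and $\bar\varphi\psi_Q$ are real.

Suppose that $\varphi$ is not identically zero.
Shrink the disc so that $\varphi$ and $\psi_P$ vanish nowhere.
Then $\psi_Q=\mu\psi_P$ for a smooth real function $\mu$,
that is, $d\beta^Q=\mu\,d\beta^P$.
Applying $d$ gives $d\mu\wedge d\beta^P_j=0$ for $j=1,2$.
Since $d\beta^P$ has rank $2$, the function $\mu$ is constant.
By analytic continuation $d\beta^Q=\mu\,d\beta^P$ on all of $B$,
which contradicts Lemma \ref{lem:ell} (2).

Therefore $\varphi=0$ over every disc, and $\eta=\pi^*O^*\eta$.
This form is exact because $H^2(B,\R)=0$.
Hence $\omega$ is exact on $X^\circ$,
and $[\omega]\in\Alg^1(X)$ by \eqref{eq:gysin}.
This contradicts Lemma \ref{lem:dual} (3). \qed

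\end{document}
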